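\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ev}{\mathfrak{E}}
\newcommand{\Don}{\mathcal{D}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hol}{Hol}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Eigenvalue varieties of links in every rank}
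\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $N\geq2$, we determine the links in $\Sph^3$ whose $\SL_N(\C)$-eigenvalue variety has a nontrivial component of maximal dimension: they are exactly the links which are not split unions of unknots and Hopf links.
The component can be chosen to be spanned by representations with dense image in $\SU(N)$.
This extends a theorem of Malabre from Brunnian links to all links, and from rank two to all ranks.
\end{abstract}

The $A$-polynomial of Cooper, Culler, Gillet, Long and Shalen \cite{CCGLS} records the peripheral eigenvalues of the representations of a knot group in $\SL_2(\C)$.
One of its factors comes from the reducible representations.
Dunfield and Garoufalidis \cite{DG} and Boyer and Zhang \cite{BZ} deduced from a theorem of Kronheimer and Mrowka \cite{KMsurgery} that there is another factor as soon as the knot is nontrivial.

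For a $3$-manifold $M$ bounded by $n$ tori, the corresponding object is Tillmann's \emph{eigenvalue variety} \cite{Tillmann}.
The construction makes sense for $\SL_N(\C)$ (compare Zickert \cite{Zickert}) and gives an algebraic set $\Ev_N(M)$ of dimension at most $(N-1)n$.
A component is called \emph{nontrivially maximal} if it has this dimension and does not lie in the part coming from reducible representations.

For $N=2$, Tillmann found such a component when $M$ is hyperbolic, and Malabre \cite{Malabre} found one for every Brunnian link other than the trivial links and the Hopf link.
Malabre asked what happens for the other links in $\Sph^3$, and for other $3$-manifolds.
Xie and Zhang \cite{XZ} have since determined the links which have an irreducible $\SU(2)$-representation with traceless meridians; their theorem does not concern the dimension of the set of eigenvalues.
In higher rank, Menal-Ferrer and Porti \cite{MFP} obtain a component of dimension $(N-1)n$ when $M$ is hyperbolic, and Daemi, Iida and Scaduto \cite{DIS} use instantons to construct nonabelian $\SU(3)$-representations of all nontrivial knot groups.

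We answer the question for all links in $\Sph^3$ and in all ranks.

\begin{theorem}\label{th:main}
Let $L$ be a link in $\Sph^3$ and let $N\geq 2$.
The eigenvalue variety $\Ev_N(L)$ has a nontrivially maximal component if and only if $L$ is not a split union of unknots and Hopf links.
In that case the component can be chosen so that the eigenvalues of representations with dense image in $\SU(N)$ are Zariski dense in it.
\end{theorem}

Malabre's theorem is the case where $N=2$ and $L$ is Brunnian.
The proof also applies to many manifolds which do not embed in $\Sph^3$.

\begin{theorem}\label{th:manifolds}
Let $M\neq T^2\times[0,1]$ be a compact, connected, orientable, irreducible $3$-manifold bounded by tori, and suppose that $H_1(T;\Q)\to H_1(M;\Q)$ is injective for some boundary torus $T$.
Then $\Ev_N(M)$ has a nontrivially maximal component for every $N\geq2$ prime to the order of the torsion subgroup of $H_1(M;\Z)$.
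\end{theorem}

The induction in \cite{Malabre} relies on the fact that the representations it constructs never kill a meridian.
This is special to Brunnian links, and in higher rank there are many more ways for a representation to degenerate on a boundary torus.
We use instead a single irreducible Dehn filling $Y$ with $b_1(Y)>0$, and we form a connected sum with a $3$-torus inside each filling solid torus.
The $3$-tori provide frames, and with these frames the peripheral holonomies can be perturbed in all directions, however degenerate they are.
If the set of eigenvalues were too small, a generic perturbation would remove all the generators of the instanton homology of the connected sum.
We show that this homology is nonzero for every $N$.

Holonomy perturbations were applied to Dehn fillings in \cite{BD,KMsurgery,Zentner}, and framing by a $3$-torus is an idea of Kronheimer and Mrowka \cite{KMknots}.
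Our nonvanishing argument follows the plan of \cite{KMP}, and passes through Lefschetz pencils as do Sivek \cite{Sivek} for $N=2$ and Daemi, Iida and Scaduto \cite{DIS} for $N=3$.
It rests on the work of Daemi and Xie \cite{DX}, but requires no computation of eigenvalues in Floer homology.

There are three sections.
The first defines $\Ev_N(M)$ and gives its algebraic properties.
The second proves the nonvanishing theorem.
In the third we construct the Dehn fillings and the perturbations, and prove Theorems~\ref{th:main} and~\ref{th:manifolds}.

\section{Eigenvalue varieties in rank $N$}\label{sec:eigen}

Throughout, $N\geq2$ is fixed and $\zeta=e^{2\pi i/N}$.
We denote by $M$ a compact, connected, oriented $3$-manifold whose boundary consists of $n\geq1$ tori $T_1,\dots,T_n$.
When $M$ is the exterior of a link $L$, we write $\Ev_N(L)$ for $\Ev_N(M)$.

\subsection{Eigenvalue varieties}

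Let $\Delta\subset\SL_N(\C)$ be the diagonal subgroup, let $\mathfrak d$ be its Lie algebra, and put $E(T_j)=\Hom(\pi_1T_j,\Delta)$.
Consider the algebraic set $\widehat R(M)$ of tuples $(\rho,k_1,\dots,k_n)$, where $\rho\colon\pi_1M\to\SL_N(\C)$ is a representation and $k_j\in\SL_N(\C)$ conjugates $\rho(\pi_1T_j)$ into the upper triangular matrices.
Every $\rho$ occurs, because the groups $\pi_1T_j$ are abelian.
Taking diagonal parts defines a regular map
\[
e\colon\widehat R(M)\longrightarrow\prod_{j=1}^nE(T_j).
\]
We call $\xi=(\xi_1,\dots,\xi_n)=e(\rho,k_1,\dots,k_n)$ a \emph{system of eigenvalues} of $\rho$.

\begin{definition}
The \emph{eigenvalue variety} $\Ev_N(M)$ is the Zariski closure of the image of $e$.
The closure of the set of systems of eigenvalues of reducible representations is denoted by $\Ev_N^{\red}(M)$.
A component of $\Ev_N(M)$ is \emph{nontrivially maximal} if it has dimension $(N-1)n$ and is not contained in $\Ev_N^{\red}(M)$.
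\end{definition}

For $N=2$ these are the definitions of \cite{Tillmann,Malabre}.
The tangent spaces of $E(T_j)$ are identified with $H^1(T_j;\mathfrak d)$, which has the symplectic form $\Omega_j(u,v)=\tr(u\cup v)[T_j]$.
Let $\Omega=\sum_j\Omega_j$.
The following standard argument justifies the word maximal.

\begin{proposition}\label{prop:isotropic}
Every component $V$ of $\Ev_N(M)$ is isotropic for $\Omega$.
In particular $\dim V\leq(N-1)n$.
\end{proposition}

\begin{proof}
By generic smoothness, the tangent vectors at a general point of $V$ are images of velocities of paths through a single point of $\widehat R(M)$.
Two such paths define classes $u,v\in H^1(M;\mathfrak{sl}_N)$, with coefficients twisted by $\rho$.
After conjugation by $k_j$, their restrictions to $T_j$ are represented by upper triangular cocycles, whose diagonal parts are the $j$-th components of the two tangent vectors.
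The trace of a product of upper triangular matrices depends only on their diagonals.
Hence the value of $\Omega$ on these vectors is $\tr(u\cup v)[\partial M]$, which is zero since $[\partial M]=0$ in $H_2(M)$.
\end{proof}

\subsection{Reducible representations}

\begin{proposition}\label{prop:exceptions}
If $L$ is a split union of unknots and Hopf links, then $\Ev_N(L)=\Ev_N^{\red}(L)$.
\end{proposition}

\begin{proof}
The group of $L$ is a free product of abelian groups, and each peripheral subgroup is conjugate into a factor.
Given $\rho$, triangularize it on each factor separately and keep the diagonal part.
This defines a diagonal representation of the free product which has, on each peripheral subgroup, the same composition factors as $\rho$.
Every system of eigenvalues of $\rho$ is one of this diagonal representation.
\end{proof}

The next lemma gives a region which reducible representations cannot reach.

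\begin{lemma}\label{lem:walls}
Let $\gamma_j\in\pi_1T_j$, and let $a_j,w_j$ be integers such that $\sum a_j\gamma_j=0$ in $H_1(M;\Z)$ and $\sum a_jw_j$ is prime to $N$.
There is $\delta>0$ such that no $\xi\in\Ev_N^{\red}(M)$ satisfies
\begin{equation}\label{eq:near}
\|\xi_j(\gamma_j)-\zeta^{w_j}\mathrm{Id}\|<\delta\qquad\text{for all }j.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\rho$ preserves a subspace of dimension $k$, with $0<k<N$.
The determinant on this subspace is a character of $H_1(M;\Z)$.
So, for any system of eigenvalues $\xi$ of $\rho$, there are $k$-element subsets $I_j\subset\{1,\dots,N\}$ with
\[
\prod_{j=1}^n\ \prod_{i\in I_j}\xi_j(\gamma_j)_{ii}^{\,a_j}=1 .
\]
There are finitely many such equations, so every point of $\Ev_N^{\red}(M)$ satisfies one of them.
When $\xi_j(\gamma_j)=\zeta^{w_j}\mathrm{Id}$ for all $j$, the left-hand side is $\zeta^{k\sum a_jw_j}\neq1$.
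We conclude by continuity.
\end{proof}

\subsection{Dense representations}

\begin{proposition}\label{prop:dense}
Let $L$ be a link in $\Sph^3$ and let $V$ be a nontrivially maximal component of $\Ev_N(L)$.
For $\xi$ outside a countable union of proper algebraic subsets of $V$, every representation with system of eigenvalues $\xi$ has Zariski dense image in $\SL_N(\C)$.
\end{proposition}

\begin{proof}
Let $\chi$ be a nontrivial algebraic character of $\Delta$.
Its differential is $x\mapsto\tr(hx)$ for some real $h\neq0$ in $\mathfrak d$.
If $\chi\circ\xi_j$ were trivial for all $\xi\in V$, the plane $H^1(T_j;\C h)$ would be $\Omega$-orthogonal to the tangent spaces of $V$ at smooth points.
These spaces are Lagrangian by Proposition~\ref{prop:isotropic}, so they would contain the plane.
This is impossible, since $\tr(h^2)\neq0$ and the plane is not isotropic.
Thus, outside countably many proper algebraic subsets of $V$, each $\xi_j$ has Zariski dense image in $\Delta$, and $\xi\notin\Ev_N^{\red}(L)$.

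Let $\rho$ have such a system of eigenvalues, and let $G$ be the Zariski closure of its image.
The closure of $\rho(\pi_1T_j)$ is a commutative algebraic group whose semisimple part maps isomorphically onto $\Delta$.
A maximal torus being its own centralizer, this closure is a maximal torus.
The group of $L$ is generated by conjugates of meridians, so $G$ is connected.

After conjugation, the Lie algebra $\mathfrak g$ of $G$ is spanned by $\mathfrak d$ and some elementary matrices $E_{ik}$.
For each $k$, the basis vector $e_k$ and the vectors $e_i$ with $E_{ik}\in\mathfrak g$ span an invariant subspace.
As $\rho$ is irreducible, $\mathfrak g$ contains all the $E_{ik}$ with $i\neq k$.
\end{proof}

\section{Instanton homology in rank $N$}\label{sec:instantons}

We use the same letter for a line bundle, its first Chern class and a dual cycle.
Write $c=\{\mathrm{pt}\}\times\Sph^1\subset T^2\times\Sph^1=T^3$.
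In a connected sum $Y\#\,nT^3$, the copies of $c$ are denoted by $c_1,\dots,c_n$.
The aim of this section is to show that the instanton homology of this sum is nonzero when $Y$ is irreducible and $b_1(Y)>0$.

\subsection{Floer homology and polynomial invariants}

A line bundle $w$ on a closed, connected, oriented $3$-manifold $Y$ is \emph{admissible} if its degree on some closed surface is prime to $N$.
Kronheimer and Mrowka \cite{KMknots} then define the instanton homology $I(Y,w)$, which we take with complex coefficients.
It is the Morse homology of the Chern--Simons functional on $\mathrm U(N)$-connections with fixed determinant $w$, and up to isomorphism it depends only on $w$ modulo $N$.
Any small regular holonomy perturbation can be used to compute it.
In particular, it vanishes if there are arbitrarily small holonomy perturbations without critical points.

For a connected manifold $X$, let $\A(X)$ be the free graded-commutative algebra on $N-1$ copies of $\bigoplus_{i\leq2}H_i(X;\C)$.
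The copies of $\alpha\in H_i(X;\C)$ are written $\alpha_{(r)}$, for $2\leq r\leq N$, and have degree $2r-i$.
A closed oriented $4$-manifold $X$ with $b^+(X)>1$ and a line bundle $w$ have a polynomial invariant
\[
\Don_{X,w}\colon\A(X)\to\C,
\]
see \cite{Kronheimer,DX}.
Its overall sign may depend on a homology orientation, and will play no role.

For $k\geq0$ let $R_k$ be the $\C$-algebra generated by commuting variables $t_{r,i}$, for $2\leq r\leq N$ and $1\leq i\leq k$, with the relations $t_{r,i}^2=0$.
Its maximal ideal $\mathfrak m$ is nilpotent.
Put $t_r=\sum_it_{r,i}$.
The monomials $\prod_rt_r^{p_r}$ with all $p_r\leq k$ are linearly independent.

We need three results from Sections 2, 3 and 6 of \cite{DX}.
The third is also recalled in \cite[Section 2]{DIS}.

\begin{theorem}[Daemi--Xie \cite{DX}]\label{th:DX}\leavevmode
\begin{enumerate}
\item[(a)] Let $S$ be a simply connected smooth projective surface with $b^+(S)>1$, let $h$ be a hyperplane class, and let $w$ be a holomorphic line bundle with $w\cdot h$ prime to $N$.
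Then $\Don_{S,w}(h_{(2)}^p)\neq0$ for some $p$.
\item[(b)] Let $(Y,w)$ be admissible, let $l^2,\dots,l^N$ be $1$-cycles in $Y$, and let $k\geq0$.
There is a $\Z/2$-graded complex of $R_k$-modules $C\otimes R_k$ which reduces modulo $\mathfrak m$ to a Floer complex $C$ of $(Y,w)$.
Its homology $\mathbb I$ is the Fukaya--Floer homology.

A $4$-manifold $X_1$ with boundary $Y$, together with an extension of $w$, relative $2$-cycles bounded by the $l^r$, and $z_1\in\A(X_1)$, defines an element of $\mathbb I$.
This element reduces to the usual relative invariant in $I(Y,w)$.
Similar data on a manifold $X_2$ with boundary $-Y$ define an $R_k$-linear form on $\mathbb I$.
If $X=X_1\cup X_2$ has $b^+(X)>1$ and $\Gamma^r$ are the glued $2$-cycles, the value of the form on the element is
\[
\Don_{X,w}\Big(z_1z_2\exp\sum_rt_r\Gamma^r_{(r)}\Big).
\]
\item[(c)] Let $F$ be a closed surface of genus at least $2$, and let $w$ be pulled back from a line bundle on $F$ of degree prime to $N$.
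Then $I(\Sph^1\times F,w)$ is spanned by the relative invariants of $(D^2\times F,\,w+jF,\,z)$, for $j\geq0$ and $z\in\A(F)$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:nakayama}
Elements of $\mathbb I$ whose reductions span $I(Y,w)$ generate $\mathbb I$ over $R_k$.
Indeed, a cycle in $C\otimes\mathfrak m^s$ can be moved into $C\otimes\mathfrak m^{s+1}$ by subtracting a boundary and a combination of representatives of these elements.
\end{remark}

\begin{remark}\label{rem:vanishing}
In particular $I(Y,w)=0$ implies $\mathbb I=0$, and then $\Don_{X,w}=0$ for every $X$ as in (b).
Indeed $H_0(X)$ and $H_1(X)$ are generated by classes from $X_1$ and $X_2$.
By polarization, $\A(X)$ is therefore spanned by the elements $z_1z_2\prod_r(\Gamma^r_{(r)})^{p_r}$.
\end{remark}

\subsection{Fibre sums}

Fix a closed oriented surface $F$ of genus $g\geq2$, a line bundle on $F$ of degree $d$ prime to $N$, and an integer $k\geq0$.
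A \emph{marked manifold} is a closed, connected, oriented $4$-manifold $X$ with a line bundle $w$, an oriented embedding $D^2\times F\subset X$, and an identification of $w$ over $D^2\times F$ with the pull-back of the fixed bundle.
Let $X^\circ$ be the closure of the complement of $D^2\times F$.

The fibre sum $X\#_FW=X^\circ\cup W^\circ$ of two marked manifolds carries the glued line bundle, and is marked by a copy of $F$ in the neck.
We have $b^+(X\#_FW)\geq b^+(X)$.
Indeed, $X^\circ$ carries a positive subspace of dimension $b^+(X)-1$ orthogonal to $F$, and $F$ has square zero and is not a torsion class in the sum.

Let $\mathcal A=R_k\otimes\A(F)[\varepsilon]$, where $\varepsilon$ is an even variable.
If $b^+(X)>1$, define an $R_k$-linear form on $\mathcal A$ by
\[
\langle X\mid z\varepsilon^j\rangle=\Don_{X,w+jF}\big(z\exp(t_2w_{(2)})\big),\qquad z\in\A(F).
\]
Let $\mathfrak n\subset\mathcal A$ be the ideal generated by the $2g(N-1)$ odd generators of $\A(F)$.
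Then
\begin{equation}\label{eq:nilpotent}
\mathfrak n^m=0\qquad\text{for }m=2g(N-1)+1,
\end{equation}
whatever the value of $k$.
The first assertion of the next lemma is a device of Mu\~noz \cite{Munoz}, also used in \cite{DX}.

\begin{lemma}\label{lem:replace}
For every marked manifold $W$ there is $\theta_W\in\mathcal A$, of pure parity, such that
\[
\langle X\#_FW\mid z\rangle=\pm\langle X\mid\theta_Wz\rangle
\]
for all $z\in\mathcal A$ and all marked $X$ with $b^+(X)>1$.
If the marking of $W$ is changed by an automorphism of the fixed line bundle, covering an orientation-preserving diffeomorphism of $F$, then $\theta_W$ can be chosen unchanged modulo $\mathfrak n$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{th:DX}(b) to $\Sph^1\times F$, with $l^2=\Sph^1\times\{d\text{ points}\}$ and the other $l^r$ empty.
By Theorem~\ref{th:DX}(c) and Remark~\ref{rem:nakayama}, the element of $\mathbb I$ defined by $W^\circ$ is an $R_k$-linear combination of those defined by the triples $(D^2\times F,w+jF,z')$.
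We may keep only the terms of the right parity.
Let $\theta_W$ be the same combination of the monomials $z'\varepsilon^j$.
Pairing with $X^\circ$ gives the formula.

Changing the marking of $W$ by $\varphi$ gives the same sum as changing that of $X$ by $\varphi^{-1}$.
The form $\langle X\mid\cdot\,\rangle$ depends on the marking only through the map $H_*(F)\to H_*(X)$.
So the formula remains true when $\theta_W$ is transformed by the corresponding automorphism of $H_*(F)$.
This automorphism fixes $H_0(F)$ and $H_2(F)$, hence acts trivially on $\mathcal A/\mathfrak n$.
\end{proof}

\begin{proposition}\label{prop:lefschetz}
For every $g\geq2$ there is an integer $d\equiv1\pmod N$ with the following property.
Let $X\to\Sph^2$ be a Lefschetz fibration with fibre $F$ of genus $g$, with nonseparating vanishing cycles and $b^+(X)>1$.
If $w\cdot F=d$, then $\Don_{X,w+jF}\neq0$ for some $j$.
\end{proposition}

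\begin{proof}
Blow up the base points of a general pencil of curves of bidegree $(2,g+1)$ in $\C\mathrm P^1\times\C\mathrm P^1$.
This gives a holomorphic Lefschetz fibration $Z\to\C\mathrm P^1$ of genus $g$, with a section $\sigma$ of square $-1$.
As $Z$ is simply connected, its vanishing cycles normally generate $\pi_1F$, and at least one of them is nonseparating.
Choose an ample line bundle $H$ congruent to $\sigma$ modulo $N$, and put $d=H\cdot F$.
Thus $d\equiv1$ and $H^2\equiv-1$ modulo $N$.
Mark $(Z,H)$ over a disc of regular values.

Let $Z_q$ be the pull-back of $Z$ by the cyclic $q$-fold cover of $\C\mathrm P^1$ branched at two points of this disc, and let $H_q$ be the pull-back of $H$.
Then $(Z_q,H_q)$ is the fibre sum of $q$ copies of $(Z,H)$.
It is a simply connected projective surface, $H_q$ is ample, and $H_q^2\equiv-q$ modulo $N$.
Moreover $b^+(Z_q)\geq b^+(Z_2)=2g+1$ for $q\geq2$.

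Now mark $(X,w)$ over a disc of regular values, and let $\ell$ be the number of critical points of $X$.
We claim that there are copies $W_1,\dots,W_\ell$ of $Z$, with markings changed as in Lemma~\ref{lem:replace}, such that $X^\circ$ is the preimage of a disc in the fibration $(W_1\#_F\cdots\#_FW_\ell)^\circ$, compatibly with the line bundles.

To see this, write $X^\circ$ as a product $D^2\times F$ to which fibrations $P_1,\dots,P_\ell$ over discs, each with one critical point, are attached over disjoint arcs of $\partial D^2$.
Over the product, identify $w$ with the pull-back of the fixed bundle.
In the base of $Z^\circ$ choose a disc which meets the boundary in an arc and contains a single critical value, with nonseparating vanishing cycle.
Let $P$ be its preimage.
Any two nonseparating curves on $F$ are related by an orientation-preserving diffeomorphism, so $P_i\cong P$ as fibrations, with the arcs corresponding.
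This isomorphism lifts to the line bundles, because $H^2(P;\Z)\cong\Z$ is detected by the degree on $F$.
After an isotopy it is given over the arc by a single automorphism $\varphi_i$ of the fixed bundle on $F$.
Let $W_i$ be $Z$ with its marking changed by $\varphi_i$.
Attaching all of $W_i^\circ$ in place of $P_i$ proves the claim.

It follows that the marked manifold
\[
S=Z_2\#_FW_1\#_F\cdots\#_FW_\ell
\]
can also be written $X\#_FW$, where $W$ is obtained from $S$ by replacing $X^\circ$ with $D^2\times F$.
In both descriptions the marked surface is a regular fibre of $S$.
By Lemma~\ref{lem:replace}, it is therefore enough to prove that $\langle S\mid\cdot\,\rangle\neq0$ for some $k$.

Choose $q\geq\ell m+2$ prime to $N$, with $m$ as in \eqref{eq:nilpotent}.
Apply Theorem~\ref{th:DX}(a) to $Z_q$, the line bundle $H_q$, and a very ample multiple of $H_q$ by an integer prime to $N$.
It shows that $\langle Z_q\mid1\rangle\neq0$ for $k$ large.
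Fix such a $k$, and put $\theta=\theta_Z$ and $\Theta=\theta_{W_1}\cdots\theta_{W_\ell}$.
By Lemma~\ref{lem:replace} we have $\theta^\ell=\Theta+\nu$ with $\nu\in\mathfrak n$.
Since $\nu^m=0$, the element $\theta^{\ell m}$ is a multiple of $\Theta$.
Hence $\theta^{q-2}=\Theta z$ for some $z\in\mathcal A$, and
\[
\langle S\mid z\rangle=\pm\langle Z_2\mid\Theta z\rangle=\pm\langle Z_2\mid\theta^{q-2}\rangle=\pm\langle Z_q\mid1\rangle\neq0.\qedhere
\]
\end{proof}

\subsection{Irreducible $3$-manifolds}

\begin{proposition}\label{prop:nonvanishing}
Let $Y$ be a closed, connected, oriented, irreducible $3$-manifold with $b_1(Y)>0$.
For every $w\in H^2(Y;\Z)$ and every $n\geq1$,
\[
I(Y\#\,nT^3,\ w+c_1+\dots+c_n)\neq0 .
\]
\end{proposition}

\begin{proof}
By Gabai \cite{GabaiI}, $Y$ has an oriented taut foliation.
From it, Kronheimer and Mrowka \cite[Section 3.1]{KMP} construct a closed symplectic $4$-manifold $X_0$ containing $Y$ as a separating hypersurface, such that $H_1(X_0;\Z)=0$, $b^+(X_0)>1$, and $H^2(X_0;\Z)\to H^2(Y;\Z)$ is onto.
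(For foliations which are not $C^2$, the contact approximations used there are provided by \cite{Bowden,KR}.)
Their manifold is closed up with Lefschetz fibrations disjoint from $Y$.
A fibre of one of these is a symplectic surface $\Sigma\subset X_0\setminus Y$ of positive genus and square zero.

Let $X_1$ be the symplectic sum \cite{Gompf} of $X_0$ and $T^2\times\Sigma$ along $\Sigma$.
Then $b^+(X_1)>1$ and $H_1(X_1;\Z)=\Z^2$, so $H^2(X_1;\Z)$ has no torsion.
Extend $w$ to $X_0$, and then to $X_1$ by using on $T^2\times\Sigma$ a class pulled back from $\Sigma$.
Products of curves in $T^2$ and in $\Sigma$ give two tori $T,T'\subset X_1\setminus Y$ of square zero with $T\cdot T'=1$.
Adding a multiple of $T'$ to $w$, we arrange that $w\cdot T=1$.

Take the side of $Y$ which does not contain $T$, and join it by $1$-handles to tubular neighbourhoods of $n$ parallel copies of $T$.
The boundary of the result is a separating hypersurface $Y'\cong Y\#\,nT^3$.
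Our class restricts on it to $w'=w+c_1+\dots+c_n$, which is admissible.

Perturb and rescale the symplectic form so that its class is integral and divisible by $N$.
By Donaldson \cite{Donaldson} and Smith \cite[Theorem 3.10]{Smith}, $X_1$ has a Lefschetz pencil whose fibres are dual to a large multiple of this class, have genus $g\geq2$, and have only nonseparating vanishing cycles.
Move $Y'$ off the base points and blow them up.
We obtain a Lefschetz fibration $X\supset Y'$ whose fibre class $F$ restricts to a multiple of $N$ in $H^2(Y';\Z)$.
Adding to $w$ a multiple of an exceptional sphere, we arrange that $w\cdot F$ is the integer $d$ of Proposition~\ref{prop:lefschetz}.
Then $\Don_{X,w+jF}\neq0$ for some $j$.
The restriction of $w+jF$ to $Y'$ is congruent to $w'$ modulo $N$, so $I(Y',w')\neq0$ by Remark~\ref{rem:vanishing}.
\end{proof}

\section{Representations of link groups}\label{sec:links}

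We now construct the components.
We first find suitable Dehn fillings, then describe a family of perturbations of their flat connections, and finally count dimensions.

\subsection{Dehn fillings}

Given a slope $\gamma_j$ on each $T_j$, we denote by $M(\gamma)$ the closed manifold obtained by filling along these slopes.
We say that $\gamma$ is \emph{good} if $M(\gamma)$ is irreducible and $\gamma_1,\dots,\gamma_n$ are linearly dependent in $H_1(M;\Q)$.
The second condition implies $b_1(M(\gamma))>0$.

\begin{proposition}\label{prop:fill}
A manifold $M$ as in Theorem~\ref{th:manifolds} has a good filling.
\end{proposition}

\begin{proof}
The kernel $\Lambda$ of $H_1(\partial M;\Q)\to H_1(M;\Q)$ is Lagrangian for the intersection form.
Its projection to $H_1(T_j;\Q)$ is therefore the orthogonal of $\Lambda\cap H_1(T_j;\Q)$.
Let $J$ be the set of indices for which this intersection is zero; by hypothesis $J\neq\emptyset$.
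For $j\notin J$ the intersection and the projection are the same line, which splits off $\Lambda$.
Hence $\Lambda_J=\Lambda\cap\bigoplus_{j\in J}H_1(T_j;\Q)$ projects onto $H_1(T_j;\Q)$ for every $j\in J$.

Choose a vector of $\Lambda_J\otimes\R$ whose projection has irrational slope for each $j\in J$, and approximate it by a sequence in $\Lambda_J$.
This gives sequences of slopes $\gamma_j$, for $j\in J$, which are linearly dependent in $H_1(M;\Q)$ and converge to irrational slopes.
For $j\notin J$, take any sequence converging to an irrational slope.
The distance from $\gamma_j$ to any fixed slope then tends to infinity.

The manifold $M$ has at least two boundary components and is irreducible, so its boundary is incompressible.
By geometrization, the pieces of its minimal torus decomposition are hyperbolic or Seifert fibred.
No piece meeting $\partial M$ is a solid torus, $T^2\times[0,1]$, or the twisted interval bundle over the Klein bottle.
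So the Seifert pieces meeting $\partial M$ have base orbifolds of negative Euler characteristic.

Far enough in the sequence, the hyperbolic pieces remain hyperbolic after filling, by Thurston's theorem \cite{Thurston}.
The Seifert pieces acquire singular fibres of arbitrarily large orders, so the Euler characteristics of their bases remain negative.
All the filled pieces are thus irreducible, with incompressible or empty boundary.
Their union $M(\gamma)$ is irreducible.
\end{proof}

\begin{proposition}\label{prop:linkfill}
If a link $L$ in $\Sph^3$ is not a split union of unknots and Hopf links, its exterior has a good filling.
\end{proposition}

\begin{proof}
The first homology of the exterior is $\Z^n$, so a filling is good if and only if it is irreducible and has $b_1>0$.
Components can be deleted by filling along their meridians.
We may therefore assume that $L$ is nonsplit and is neither the unknot nor the Hopf link.
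Its exterior is then irreducible and is not $T^2\times[0,1]$.
If two components have nonzero linking number, their boundary tori inject in rational homology, and Proposition~\ref{prop:fill} applies.

Otherwise, pass to a minimal nontrivial sublink.
It is Brunnian and is not the Hopf link.
As explained in \cite[Section 2.2]{Malabre}, theorems of Mathieu \cite{Mathieu} and of Mangum and Stanford \cite{MS} show that $1/2$-surgery on one component of a nontrivial, non-Hopf Brunnian link with at least two components gives another nontrivial, non-Hopf Brunnian link in $\Sph^3$.
By repeating this, we fill all the boundary tori but one and obtain the exterior of a nontrivial knot.
Its $0$-filling has $b_1=1$ and is irreducible by Gabai \cite[Corollary 8.3]{GabaiIII}.
\end{proof}

\subsection{Perturbed flat connections}

Fix oriented slopes $\gamma_j$, complete them to bases $(\gamma_j,\beta_j)$ of $\pi_1T_j$, and fix integers $w_j$.
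Form $Y'=M(\gamma)\#\,nT^3$ by performing one connected sum inside each filling solid torus, away from its core $K_j$.
Put
\[
w'=\sum_jw_jK_j+\sum_jc_j .
\]
We take the connection on the determinant to be trivial outside a thin neighbourhood of this cycle.
Outside that neighbourhood, a projectively flat connection is a flat $\SU(N)$-connection.
With suitable orientations, its holonomy is $\zeta^{w_j}$ around $K_j$ and $\zeta$ around $c_j$.

We recall the effect of a holonomy perturbation; see \cite{BD} for $N=2$.
Let $\Sph^1\times D^2\subset Y'$ be disjoint from the neighbourhood of $w'$, let $\nu$ be a $2$-form of integral $1$ supported in the interior of $D^2$, and let $h$ be a smooth class function.
Add to the Chern--Simons functional the term
\[
A\longmapsto\int_{D^2}h\big(\Hol_{\Sph^1\times\{z\}}A\big)\,\nu(z).
\]
At a critical point $A$, the curvature on the solid torus is $\phi\,\nu$, where $\phi$ is a fixed nonzero real multiple of the gradient $\nabla h(\Hol A)\in\mathfrak{su}(N)$.
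This curvature vanishes on the $\Sph^1$-direction, so $\Hol A$ and $\phi$ are parallel.
If $\nu=d\eta$ on $D^2$, then $A-\phi\,\eta$ is flat.
The holonomy around $\partial D^2$ is therefore $\exp(\pm\phi)$.

Let $\Pi$ be the orthogonal projection from the complex $N\times N$ matrices to $\mathfrak{su}(N)$.
For $s\in\C$, the gradient of $y\mapsto\mathrm{Re}(s\tr y)$ is $-\Pi(sy)$.
Taking for $h$ a suitable constant multiple of this function, we obtain the relation
\begin{equation}\label{eq:perturbed}
\rho(\mu)=\exp\Pi\big(s\,\rho(\lambda)\big)
\end{equation}
between the holonomies of a meridian $\mu$ of the solid torus and of the longitude $\lambda$ based along the same path.
We call this the perturbation \emph{with parameter $s$} along the framed knot $\Sph^1\times\{0\}$.
Perturbations along disjoint knots can be added, and a critical point is projectively flat outside their neighbourhoods.

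\begin{lemma}\label{lem:graph}
For each $j$ there are a framed link $\mathcal J_j$ with $N^2$ components in the $j$-th component of $Y'\setminus M$, an open ball $O\subset\C^{N^2}$ centred at $0$, and a smooth map $\Psi_j\colon O\times\SU(N)\to\SU(N)$ such that:
\begin{itemize}
\item for every $g$, we have $\Psi_j(0,g)=\zeta^{w_j}\mathrm{Id}$, and $s\mapsto\Psi_j(s,g)$ is a submersion;
\item if we perturb along $\mathcal J_1,\dots,\mathcal J_n$ with parameters $s_1,\dots,s_n\in O$, then the pair of holonomies of any critical point along $(\gamma_j,\beta_j)$ is conjugate in $\SU(N)$ to $(\Psi_j(s_j,g),g)$ for some $g$.
\end{itemize}
\end{lemma}

\begin{proof}
We drop the index $j$.
Cut the component of $Y'\setminus\operatorname{int}M$ along a torus $T^2\times\{\mathrm{pt}\}$ of the summand $T^3$.
This gives
\[
Q=(\Sph^1\times D^2)\#(T^2\times[0,1]),\qquad\pi_1Q=\langle\beta\rangle*\langle a,b\mid[a,b]\rangle .
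\]
The base point lies on the boundary $\gamma$ of a meridian disc $D$ which meets $K$ once.
We choose the loops $a$ and $b$ on $T^2\times\{0\}$, joined to the base point by a common arc, so that their commutator is a meridian of $c$.

For $0\leq p,q<N$, choose disjoint framed knots $J_{pq}$ in the interior of $Q$, avoiding $w'$ and this arc.
We require that $J_{pq}$ cross $D$ exactly once and represent $\beta a^pb^q$ when based by a path in $D$.
Let $\mathcal J$ be their union and let $\Gamma=\pi_1(Q\setminus(\mathcal J\cup K\cup c))$.
The punctured disc $D$ gives a relation
\begin{equation}\label{eq:disc}
\gamma=\mu_K\prod_{p,q}\mu_{pq}
\end{equation}
in $\Gamma$, where $\mu_K$ and $\mu_{pq}$ are meridians of $K$ and $J_{pq}$ based by paths in $D$.
The corresponding longitude $\lambda_{pq}$ maps to $\beta a^pb^q$ in $\pi_1Q$.

The group $\Gamma$ is finitely generated, and the kernel of $\Gamma\to\pi_1Q$ is generated by conjugates of meridians.
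So $\Gamma$ is generated by $\beta,a,b$, finitely many meridians of $K\cup c$, and finitely many meridians $\mu_1,\dots,\mu_e$ of $\mathcal J$, among which we include the $\mu_{pq}$.
For each $\mu_i$, write the corresponding longitude as a word $\lambda_i$ in these generators.

A critical point gives a representation $\rho\colon\Gamma\to\SU(N)$ with $[\rho(a),\rho(b)]=\zeta\,\mathrm{Id}$.
Up to conjugation there is exactly one pair $(A,B)$ in $\SU(N)$ with this commutator.
It consists of scalar multiples of $\mathrm{diag}(1,\zeta,\dots,\zeta^{N-1})$ and of a cyclic permutation matrix, and the $N^2$ products $A^pB^q$ form a basis of the complex $N\times N$ matrices.
Conjugate $\rho$ so that $\rho(a)=A$ and $\rho(b)=B$.
Put $g=\rho(\beta)$ and $x_i=\rho(\mu_i)$.

The meridians of $K\cup c$ have prescribed scalar images, so each word $\lambda_i$ defines a smooth map $\lambda_i(g,x)$ from $\SU(N)\times\SU(N)^e$ to $\SU(N)$.
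By \eqref{eq:perturbed},
\begin{equation}\label{eq:system}
x_i=\exp\Pi\big(s_{(i)}\,\lambda_i(g,x)\big),\qquad1\leq i\leq e,
\end{equation}
where $s_{(i)}$ is the parameter of the knot with meridian $\mu_i$.
At $s=0$ the right-hand side is constant, and for small $s$ all the solutions are uniformly close to $\mathbf 1=(\mathrm{Id},\dots,\mathrm{Id})$.
By the implicit function theorem and the compactness of $\SU(N)$, the system \eqref{eq:system} has a unique solution $x(s,g)$ for $s$ in a small ball $O$ and all $g\in\SU(N)$, and this solution is smooth.
Define
\[
\Psi(s,g)=\zeta^{w}\prod_{p,q}x_{pq}(s,g),
\]
with the factors ordered as in \eqref{eq:disc}.
Then $\Psi(0,g)=\zeta^w\mathrm{Id}$ and $\rho(\gamma)=\Psi(s,\rho(\beta))$.

It remains to differentiate in $s$.
When $x=\mathbf 1$, the evaluation of words factors through $\pi_1Q$ modulo scalars.
Thus $\lambda_{pq}(g,\mathbf 1)=u_{pq}\,gA^pB^q$ for some roots of unity $u_{pq}$, and the derivative of $\zeta^{-w}\Psi(\cdot,g)$ at $0$ is
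\[
s\longmapsto\Pi\Big(\sum_{p,q}s_{pq}u_{pq}\,gA^pB^q\Big).
\]
The matrices $gA^pB^q$ form a basis, so this map is onto $\mathfrak{su}(N)$.
By compactness, $\Psi(\cdot,g)$ is a submersion for all $g$ after shrinking $O$.
\end{proof}

\subsection{Maximal components}

Theorems~\ref{th:main} and~\ref{th:manifolds} will follow from the next statement.

\begin{theorem}\label{th:criterion}
Suppose that $M(\gamma)$ is irreducible and that $\sum a_j\gamma_j=0$ in $H_1(M;\Z)$, with $\gcd(a_1,\dots,a_n,N)=1$.
Then $\Ev_N(M)$ has a nontrivially maximal component $V$.
Moreover, $V$ contains a semialgebraic set of real dimension $(N-1)n$ consisting of systems of eigenvalues of $\SU(N)$-representations.
\end{theorem}

\begin{proof}
Choose integers $w_j$ with $\sum a_jw_j\equiv1\pmod N$, and let $\delta$ be given by Lemma~\ref{lem:walls}, for the operator norm.
Let $\mathcal B$ be the set of systems of eigenvalues of representations $\pi_1M\to\SU(N)$ which satisfy \eqref{eq:near}.
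With $U=\Delta\cap\SU(N)$, it is a semialgebraic subset of the compact torus $\prod_j\Hom(\pi_1T_j,U)$, and it is disjoint from $\Ev_N^{\red}(M)$.
We claim that
\begin{equation}\label{eq:dimension}
\dim_\R\mathcal B\geq(N-1)n .
\end{equation}

Suppose not.
Let $\widetilde{\mathcal B}\subset(\SU(N)\times\SU(N))^n$ be the set obtained from the tuples $(\xi_j(\gamma_j),\xi_j(\beta_j))_j$, for $\xi\in\mathcal B$, by conjugating the $n$ pairs independently.
It is a semialgebraic image of $\mathcal B\times(\SU(N)/U)^n$, so
\[
\dim_\R\widetilde{\mathcal B}<(N-1)n+(N^2-N)n=n\dim\SU(N).
\]
Shrink the ball $O$ of Lemma~\ref{lem:graph} so that each $\Psi_j$ stays within distance $\delta$ of $\zeta^{w_j}\mathrm{Id}$.
The map
\[
O^n\times\SU(N)^n\to(\SU(N)\times\SU(N))^n,\qquad(s,g)\mapsto\big(\Psi_j(s_j,g_j),g_j\big)_j
\]
is a submersion.
The preimage of $\widetilde{\mathcal B}$ is therefore a finite union of submanifolds of codimension greater than $n\dim\SU(N)$, that is, of dimension less than $\dim O^n$.
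Its projection to $O^n$ has measure zero, so there are arbitrarily small $s$ outside this projection.

Perturb with such parameters $s$.
The cycle $w'$ and the links $\mathcal J_j$ miss $M$, so a critical point would restrict to an $\SU(N)$-representation of $\pi_1M$.
By Lemma~\ref{lem:graph}, its systems of eigenvalues would lie in $\mathcal B$, and some $(s,g)$ would be mapped into $\widetilde{\mathcal B}$.
Hence there are no critical points, and $I(Y',w')=0$.
But $M(\gamma)$ is irreducible with $b_1>0$, so this contradicts Proposition~\ref{prop:nonvanishing}.
This proves \eqref{eq:dimension}.

The compact torus is a real form of $\prod_jE(T_j)$.
So the real dimension of a semialgebraic subset of it equals the complex dimension of its Zariski closure.
By \eqref{eq:dimension} and Proposition~\ref{prop:isotropic}, some component $V$ of $\Ev_N(M)$ satisfies
\[
\dim_\R(V\cap\mathcal B)=\dim_\C V=(N-1)n .
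\]
It is not contained in $\Ev_N^{\red}(M)$, because it meets $\mathcal B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:manifolds}]
Take a good filling $\gamma$, by Proposition~\ref{prop:fill}.
There are integers $b_j$ with greatest common divisor $1$ such that $\sum b_j\gamma_j$ is a torsion class.
Its order $\tau$ is prime to $N$, and Theorem~\ref{th:criterion} applies with $a_j=\tau b_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Split unions of unknots and Hopf links have no nontrivially maximal component, by Proposition~\ref{prop:exceptions}.
Any other link has a good filling, by Proposition~\ref{prop:linkfill}.
The homology of the exterior has no torsion, so the slopes satisfy a relation whose coefficients have greatest common divisor $1$.
Theorem~\ref{th:criterion} then gives a nontrivially maximal component $V$, for every $N$.

A proper algebraic subset of $V$ meets $\mathcal B$ in real dimension less than $(N-1)n$, so countably many of them cannot cover $V\cap\mathcal B$.
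The points of $V\cap\mathcal B$ to which Proposition~\ref{prop:dense} applies are therefore Zariski dense in $V$.
They are systems of eigenvalues of $\SU(N)$-representations whose images are Zariski dense in $\SL_N(\C)$, and hence dense in $\SU(N)$.
\end{proof}

\begin{remark}
Outside $\Sph^3$ we do not obtain a complete classification.
For example, Theorem~\ref{th:criterion} says nothing about a manifold with one boundary torus whose filling along the rational longitude is $\Sph^1\times\Sph^2$.
\end{remark}

\end{document}
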